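\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Local Tb theorems and Hardy inequalities at the $L^1$ endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local $Tb$ theorem for Riesz transforms with nonnegative test functions that are only integrable. It holds in every dimension and codimension, for non-doubling measures, and it needs no buffer, no maximal truncation and no weak boundedness hypothesis. For these operators and test functions, this answers a question of S.~Hofmann for all exponents, including $p=1$. The proof rests on a Hardy type inequality for positive measures, which we derive from the testing condition itself by optimal transport. In codimension at most one, it also shows that the $L^1$ norm of the Riesz transform of a measure controls its maximal density in weak $L^1$. Consequently, the Lipschitz harmonic capacity of a set is comparable to the reciprocal of the least mean force that a unit charge placed near the set exerts on itself.
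\end{abstract}

\subjclass[2020]{42B20, 28A75, 31B15}
\keywords{Local Tb theorem, Riesz transforms, Hardy type inequalities, Cotlar inequality, optimal transport}

\maketitle
\tableofcontents

\section{Introduction}

A local $Tb$ theorem deduces the $L^2$ boundedness of a singular integral $T$ from its action on one function $b_Q$ for each cube $Q$. Hofmann asked in \cite[question 3.3.1]{H} whether it is enough to control $b_Q$ in $L^p(Q)$ and $Tb_Q$ in $L^{p'}(Q)$, with $p$ arbitrarily close to $1$. The question came from the problem of deducing uniform rectifiability from $L^p$ bounds on Poisson kernels, later solved in \cite{HMU}. In that problem $T$ is the Riesz transform and the $b_Q$ are nonnegative.

Theorem \ref{main} answers the question in this setting, and reaches $p=1$. Besides a normalization of $b_Q\geq 0$, its only hypothesis is
\[ \int |Tb_Q|\, b_Q\, d\mu\leq C\mu(Q), \]
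which follows from Hofmann's conditions for any $p$ by H\"older's inequality. The theorem applies to the $s$-dimensional Riesz transform in $\R^d$ for every $0<s\leq d$, and to a wider class of kernels which we call repulsive. The measure $\mu$ need not be doubling. We use the sign of the kernel and of the test functions in an essential way, and we make no claim about Hofmann's question for general kernels or for test functions which change sign.

The first local $Tb$ theorem, with bounded test functions, is due to Christ \cite{Ch}. The range $p\geq2$ was reached in \cite{AY}, after the dyadic model case of \cite{AHMTT}, and for non-doubling measures in \cite{LM}. Below $2$, Auscher and Routin \cite{AR} needed a weak boundedness hypothesis and a buffer, that is, control of $Tb_Q$ on an enlargement of $Q$. Hyt\"onen and Nazarov \cite{HN} removed the former and kept the latter. Without a buffer, Martikainen, Mourgoglou and Tolsa \cite{MMT} obtained all $p>1$ when $s\leq1$, and $p$ close to $2$ when $s>1$. Much rougher test functions are allowed in \cite{MMVu}, but there the hypothesis bears on the maximal truncation $T_*b_Q$. Passing from $T$ to $T_*$ is the whole difficulty here.

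Auscher and Routin traced the obstruction for small $p$ to Hardy type inequalities, which hold only for suitable pairs of exponents. For $\nu=b_Q\mu$, one would like to bound
\[ \int_{B}\int_{2B\setminus B}\frac{d\nu(x)\,d\nu(y)}{|x-y|^s}, \]
at least on average over the radius of $B$. If $s>1$, the $L^1$ norm of $b_Q$ gives no such bound. We show that the testing condition does. The reason is that a cluster of charges of one sign pushes itself apart, so that $T\nu$ cannot be small where $\nu$ is too concentrated. To detect all the clusters at once, we pair $T\nu$ with the gradient of a convex function built from Brenier's theorem \cite{Br}. This device is inspired by the use of optimal transport in Michael--Simon inequalities \cite{Ca} and in Serre's inequality for positive tensors \cite{Se}; see also \cite{AT} for the positive tensor attached to a Riesz interaction. The outcome is a pointwise Cotlar inequality for measures with no growth bound (Theorem \ref{HC}).

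This inequality has a second application. Lower bounds for the Riesz transform $R\nu$ in terms of the densities of $\nu$ are a central and difficult part of \cite{ENV,JNRT,DT,To3}, where they are proved in $L^2$ for $s\geq d-1$. Combining Theorem \ref{HC} with the variational argument of Eiderman, Nazarov and Volberg \cite{ENV}, we obtain in a few pages the endpoint estimate
\[ \nu\Big(\Big\{x:\ \sup_{r>0}\frac{\nu(B(x,r))}{r^s}>t\Big\}\Big)\leq\frac Ct\int|R\nu|\,d\nu \]
for $d-1\leq s<d$ and compactly supported $\nu$ with bounded Lebesgue density. It leads to a new description of the Lipschitz harmonic capacity.

Section 2 contains the definitions and the known results that we use, and Section 3 the statements. In Section 4 we deduce the local $Tb$ theorem and the corollaries from Theorems \ref{HC} and \ref{weak}. The Cotlar inequality is proved in Section 5 and the weak type estimate in Section 6. Both depend on the Hardy type inequality, whose proof in Section 7 is independent of Sections 4 to 6.

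\section{Notations and preliminaries}

We work in $\R^d$ and fix $0<s\leq d$. Measures are nonnegative Radon measures unless we say otherwise, and $\|\nu\|$ is the total variation of $\nu$. Balls are closed, and $B_r=B(0,r)$. Constants in $\lesssim$ and $\approx$ depend only on $d$, $s$ and the constants in the hypotheses. A measure $\mu$ has \emph{$s$-growth} with constant $C_0$ if $\mu(B(x,r))\leq C_0r^s$ for all $x$ and $r$.

\subsection{Maximal functions} We set
\[ M_r\nu(x)=\sup_{\rho\geq r}\frac{\nu(B(x,\rho))}{\rho^s},\qquad M\nu(x)=\sup_{r>0}M_r\nu(x). \]
For a vector measure $\sigma$ and $x\in\supp\nu$, we set
\[ \mathcal M_\nu\sigma(x)=\sup_{r>0}\frac{|\sigma|(B(x,r))}{\nu(B(x,r))}. \]
By the Besicovitch covering theorem,
\begin{equation}\label{besi}
\nu(\{\mathcal M_\nu\sigma>t\})\lesssim \|\sigma\|/t,
\end{equation}
and $h\mapsto\mathcal M_\nu(h\nu)$ is bounded on $L^2(\nu)$, uniformly in $\nu$.

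\subsection{Singular integral operators}

\begin{definition}
A \emph{repulsive kernel} is a function $K(x,y)=k(x,y)(x-y)$, defined for $x\neq y$, where $k$ is real and symmetric and, for some $\Lambda\geq1$ and $0<\alpha\leq1$,
\begin{equation}\label{size}
\Lambda^{-1}|x-y|^{-s-1}\leq k(x,y)\leq\Lambda|x-y|^{-s-1},
\end{equation}
\begin{equation}\label{smooth}
|K(x,y)-K(x',y)|\leq\Lambda\frac{|x-x'|^\alpha}{|x-y|^{s+\alpha}}\quad\text{if } |x-x'|\leq|x-y|/2.
\end{equation}
\end{definition}

Such a kernel is antisymmetric. The main example is the Riesz kernel $(x-y)/|x-y|^{s+1}$, and the Euclidean norm may be replaced by any other norm. For a finite measure $\nu$ we write
\[ T_\varepsilon\nu(x)=\int_{|x-y|>\varepsilon}K(x,y)\,d\nu(y),\qquad T_*\nu=\sup_{\varepsilon>0}|T_\varepsilon\nu|, \]
with $R$ in place of $T$ for the Riesz kernel. We say that $T$ is bounded on $L^2(\mu)$ if the operators $h\mapsto T_\varepsilon(h\mu)$ are, uniformly in $\varepsilon$. The class of repulsive kernels is invariant under $K\mapsto r^sK(x_0+r\,\cdot,x_0+r\,\cdot)$, so we may translate and rescale freely.

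We use two known criteria. The first is the case $b=1$ of the $Tb$ theorem of Hyt\"onen and Martikainen \cite{HM} for upper doubling measures. Its weak boundedness hypothesis is void for antisymmetric kernels.

\begin{lem}\label{T1}
Let $\nu$ be a finite measure. Let $\lambda(x,r)$ be nondecreasing in $r$, with $\lambda(x,2r)\lesssim\lambda(x,r)$ and $\nu(B(x,r))\leq\lambda(x,r)$. Let $L$ be a bounded antisymmetric kernel such that
\[ |L(x,y)|\lesssim\frac1{\lambda(x,|x-y|)},\qquad |L(x,y)-L(x',y)|\lesssim\frac{|x-x'|^\alpha}{|x-y|^\alpha\lambda(x,|x-y|)} \]
for $|x-x'|\leq|x-y|/2$. If $|\int L(x,y)\,d\nu(y)|\lesssim1$ for all $x$, then the operator with kernel $L$ has norm $\lesssim1$ on $L^2(\nu)$.
\end{lem}

The second is the good $\lambda$ method; see \cite[Chapter 2, in particular Theorem 2.22]{To2}.

\begin{lem}\label{pieces}
Let $\mu$ have $s$-growth and let $\theta>0$. Suppose that every cube $Q$ contains a Borel set $G$ with $\mu(G)\geq\theta\mu(Q)$ such that $T$ is bounded on $L^2(\mu|_G)$, uniformly in $Q$. Then $T$ is bounded on $L^2(\mu)$.
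\end{lem}

\subsection{The force of a measure} Put
\[ m=\max(1,\lfloor s\rfloor),\qquad D=\frac{sm}{m+1}. \]
Since $s<m+1$, and $s\geq m$ when $m\geq2$, we have
\begin{equation}\label{D}
\max(s-1,m-1)<D<s.
\end{equation}
A finite measure $\nu$ is \emph{diffuse} if it is the limit of an increasing sequence of compactly supported measures $\nu_j$, each of which has $D$-growth with some constant. This is a qualitative condition. It holds if $\nu$ is absolutely continuous with respect to a measure with $s$-growth, or if $M\nu<\infty$ $\nu$-almost everywhere.

The \emph{total force} of $\nu$ is
\[ F(\nu)=\liminf_{\varepsilon\to0}\int|T_\varepsilon\nu|\,d\nu. \]

\begin{lem}\label{force}
Let $K$ be repulsive and let $\nu$ be diffuse with $F(\nu)<\infty$. There is an $\R^d$-valued measure $f_\nu$ with $\|f_\nu\|\leq F(\nu)$ such that, for every compactly supported Lipschitz vector field $w$,
\begin{equation}\label{fdef}
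\int w\cdot df_\nu=\frac12\iint(w(x)-w(y))\cdot K(x,y)\,d\nu(x)\,d\nu(y).
\end{equation}
The double integral converges absolutely.
\end{lem}

The proof is in Section 7. One should think of $f_\nu$ as $(T\nu)\,\nu$.

\section{Main results and comments}

\begin{thm}\label{main}
Let $\mu$ be a measure on $\R^d$ with $s$-growth and let $T$ have a repulsive kernel. If there is a positive $L^1$ system adapted to $T$, then $T$ is bounded on $L^2(\mu)$.
\end{thm}

The hypothesis has the following meaning.

\begin{definition}
A \emph{positive $L^1$ system adapted to $T$} is a family of Borel functions $b_Q\geq0$, indexed by the cubes of $\R^d$, such that for some $\delta>0$ and $C_A<\infty$,
\begin{equation}\label{a1}
\mu(\{x\in Q:\ b_Q(x)\geq\delta\})\geq\delta\mu(Q),
\end{equation}
\begin{equation}\label{a2}
\int b_Q\,d\mu\leq C_A\,\mu(Q),
\end{equation}
\begin{equation}\label{a3}
\liminf_{\varepsilon\to0}\int|T_\varepsilon(b_Q\mu)|\,b_Q\,d\mu\leq C_A\,\mu(Q).
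\end{equation}
\end{definition}

The condition is also necessary, as one sees by taking $b_Q=1_Q$. Let us compare it with the usual ones.
\begin{enumerate}
\item Suppose that $b_Q\geq0$ is supported on $Q$ and that, for some $p>1$,
\[ \int_Qb_Q\,d\mu=\mu(Q),\qquad \int_Q\big(b_Q^p+|T_\varepsilon(b_Q\mu)|^{p'}\big)\,d\mu\leq C\mu(Q) \]
along a sequence $\varepsilon\to0$. These are Hofmann's conditions, and H\"older's inequality gives \eqref{a1}, \eqref{a2} and \eqref{a3}. For $p=1$, condition \eqref{a1} is weaker than uniform integrability.
\item Complex test functions with nonnegative real part are covered too. As $K$ is real, it suffices to take real parts.
\item Nothing is asked of $T(b_Q\mu)$ where $b_Q$ vanishes, and nothing is asked of the support of $b_Q$.
\end{enumerate}

Recall that $\mu$ is $n$-Ahlfors--David regular if $\mu(B(x,r))\approx r^n$ for $x\in\supp\mu$ and $0<r<\operatorname{diam}(\supp\mu)$. We refer to \cite{DS} for uniform rectifiability. The geometric criterion behind Hofmann's question now holds in every codimension.

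\begin{cor}\label{UR}
Let $1\leq n<d$ be an integer. An $n$-Ahlfors--David regular measure on $\R^d$ is uniformly rectifiable if and only if it has a positive $L^1$ system adapted to the $n$-dimensional Riesz transform.
\end{cor}

Theorem \ref{main} comes from the next result, which concerns a single measure. We stress that $\nu$ is not assumed to have $s$-growth and that $T$ is not assumed to be bounded.

\begin{thm}\label{HC}
Let $K$ be repulsive and let $\nu$ be diffuse with $F(\nu)<\infty$.
\begin{enumerate}
\item \emph{(Hardy type inequality)} For every ball $B=B(x_0,r)$,
\begin{equation}\label{hardy}
\frac1r\int_B\int_B\frac{d\nu(x)\,d\nu(y)}{|x-y|^{s-1}}\lesssim\nu(4B)\,M_r\nu(x_0)+|f_\nu|(2B).
\end{equation}
\item \emph{(Cotlar inequality)} For every $x\in\supp\nu$ and $r>0$,
\begin{equation}\label{cotlar}
|T_r\nu(x)|\lesssim M_r\nu(x)+\mathcal M_\nu f_\nu(x).
\end{equation}
\item For $A>0$, let $G_A=\{x\in\supp\nu:\ M\nu(x)+\mathcal M_\nu f_\nu(x)\leq A\}$. Then $\nu|_{G_A}$ has $s$-growth with constant $2^sA$, and $T$ is bounded on $L^2(\nu|_{G_A})$ with norm $\lesssim A$.
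\end{enumerate}
\end{thm}

By Fubini's theorem, the left side of \eqref{hardy} dominates
\[ \int_0^1\int_{tB}\int_{B\setminus tB}\frac{d\nu(x)\,d\nu(y)}{|x-y|^s}\,dt, \]
which explains the name. For $s>1$ some condition like diffuseness is needed, since a point mass has zero force and infinite energy.

\begin{cor}\label{rect}
Let $s=n=d-1\geq1$ and let $E\subset\R^d$ be a Borel set with $\mathcal H^n(E)<\infty$. If $b\geq0$ is integrable on $E$ and $F(b\,\mathcal H^n|_E)<\infty$ for the Riesz kernel, then $\{x\in E:\ b(x)>0\}$ is $n$-rectifiable.
\end{cor}

For the Riesz kernel in codimension at most one, the density term in \eqref{cotlar} is itself controlled by the force. If $s<d$ and $\nu$ has bounded Lebesgue density and compact support, the untruncated integral $R\nu$ converges absolutely and is continuous, and $f_\nu=(R\nu)\,\nu$.

\begin{thm}\label{weak}
Let $d\geq2$ and $d-1\leq s<d$. There are $c,C>0$, depending only on $d$ and $s$, such that for every compactly supported measure $\nu$ with bounded Lebesgue density and every $t>0$,
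\[ \nu(\{M\nu+R_*\nu>t\})\leq\frac Ct\int_{\{|R\nu|>ct\}}|R\nu|\,d\nu. \]
In particular, $\|M\nu+R_*\nu\|_{L^p(\nu)}\leq C_p\|R\nu\|_{L^p(\nu)}$ for $1<p\leq\infty$.
\end{thm}

For a compact set $E$, let $\gamma_{s,+}(E)$ be the supremum of $\|\mu\|$ over the measures $\mu$ on $E$ with $|R\mu|\leq1$ Lebesgue almost everywhere. When $s=d-1$ it is comparable to the Lipschitz harmonic capacity \cite{Vo}, and in the plane to the analytic capacity \cite{To1}.

\begin{cor}\label{cap}
Let $d\geq2$ and $d-1\leq s<d$. Let $\mathcal F_\eta(E)$ be the infimum of $\int|R\nu|\,d\nu$ over the probability measures $\nu$ with bounded Lebesgue density supported in the closed $\eta$-neighborhood $E_\eta$ of $E$. Then
\[ \gamma_{s,+}(E)\approx\lim_{\eta\to0}\frac1{\mathcal F_\eta(E)}. \]
\end{cor}

Newtonian capacity is defined by the same recipe, with the potential in place of the modulus of the force. No growth condition is imposed on $\nu$.

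\begin{remark}
We do not prove Theorem \ref{weak} for $s<d-1$, because our argument uses the maximum principle of Lemma \ref{max}. In that range, the case $p=\infty$ would already imply the maximum principle for positive measures studied in \cite{EN}.
\end{remark}

\section{Proofs of Theorem \ref{main} and of the corollaries}

In this section we take Theorems \ref{HC} and \ref{weak} for granted.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $Q$ with $\mu(Q)>0$. Put $\nu=b_Q\mu$ and $S=\{x\in Q:\ b_Q(x)\geq\delta\}$. The measure $\nu$ is diffuse, and $\|\nu\|$ and $\|f_\nu\|$ are at most $C_A\mu(Q)$. We also have $\mu|_S\leq\delta^{-1}\nu$, and $M\nu\leq C_0\mathcal M_\mu\nu$ on $\supp\mu$. By \eqref{besi},
\[ \mu(S\setminus G_A)\leq\mu(\{C_0\mathcal M_\mu\nu>A/2\})+\delta^{-1}\nu(\{\mathcal M_\nu f_\nu>A/2\})\lesssim\mu(Q)/A. \]
In view of \eqref{a1}, we can choose $A$, independent of $Q$, so that $G=S\cap G_A$ satisfies $\mu(G)\geq\delta\mu(Q)/2$. Since $\mu|_G\leq\delta^{-1}\nu|_{G_A}$, part (3) of Theorem \ref{HC} shows that $T$ is bounded on $L^2(\mu|_G)$ with norm $\lesssim A/\delta$. Lemma \ref{pieces} concludes the proof.
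\end{proof}

\begin{proof}[Proof of Corollary \ref{UR}]
By Theorem \ref{main}, such a system exists exactly when $R$ is bounded on $L^2(\mu)$. Uniform rectifiability implies this boundedness \cite{DS}. The converse is the solution of the David--Semmes problem: see \cite{MMV,Fa} for $n=1$, \cite{NToV1} for $n=d-1$, and the preprint \cite[Theorem 1.3]{OAI} for $2\leq n\leq d-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rect}]
Let $\nu=b\,\mathcal H^n|_E$. A finite measure has finite upper $n$-density outside an $\mathcal H^n$-null set. Hence $M\nu<\infty$ $\nu$-almost everywhere, and $\nu$ is diffuse. The sets $E_j=E\cap G_j\cap\{b\geq1/j\}$ cover $\mathcal H^n$-almost all of $E\cap\{b>0\}$, and $R$ is bounded on $L^2(\mathcal H^n|_{E_j})$ by Theorem \ref{HC}. By \cite{NToV2}, a set of finite $\mathcal H^n$ measure in $\R^{n+1}$ with this property is rectifiable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cap}]
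If $\mu\neq0$ is admissible for $\gamma_{s,+}(E)$, a mollification $\nu$ of $\mu/\|\mu\|$ satisfies $|R\nu|\leq1/\|\mu\|$. Thus $\gamma_{s,+}(E)\leq1/\mathcal F_\eta(E)$.

For the converse we recall a standard fact \cite{Vo,Pr}. If a compactly supported measure $\mu$ has $s$-growth with constant $1$ and $R$ has norm at most $1$ on $L^2(\mu)$, then $\gamma_{s,+}(\supp\mu)\gtrsim\|\mu\|$. Now let $\nu$ be admissible for $\mathcal F_\eta(E)$. By Theorem \ref{weak} and \eqref{besi}, $\nu(G_A)\geq1/2$ for some $A\approx F(\nu)$. By Theorem \ref{HC}, the fact applies to $\mu=cA^{-1}\nu|_{G_A}$. Hence $\gamma_{s,+}(E_\eta)\gtrsim1/\mathcal F_\eta(E)$. Finally $\gamma_{s,+}(E_\eta)\to\gamma_{s,+}(E)$, because the condition $|R\mu|\leq1$ is preserved under weak limits.
\end{proof}

\section{Cotlar inequality and suppressed kernels}

Here we deduce parts (2) and (3) of Theorem \ref{HC} from part (1). We write $f=f_\nu$.

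\subsection{Removing the far field} Let
\[ \nu_0=\nu|_{B_4},\qquad a=\nu(B_4),\qquad P=M_1\nu(0),\qquad E(x)=\int_{|y|>4}K(x,y)\,d\nu(y). \]
Then $a\leq4^sP$. Summing \eqref{smooth} over dyadic annuli gives
\begin{equation}\label{osc}
|E(x)-E(0)|\lesssim P\qquad(x\in B_2).
\end{equation}
For a Lipschitz field $w$ supported in $B_2$, formula \eqref{fdef} becomes
\begin{equation}\label{split}
\int w\cdot df=\frac12\iint(w(x)-w(y))\cdot K(x,y)\,d\nu_0(x)\,d\nu_0(y)+\int w\cdot E\,d\nu.
\end{equation}

\subsection{Proof of \eqref{cotlar}} We follow the usual scheme of averaging over a doubling ball, as in \cite{NTV1,JN}. Inequality \eqref{hardy} replaces the growth condition in the estimate of the local term.

Let $x\in\supp\nu$ and $r_i=16^ir$. As $\nu$ is finite and $\nu(B(x,r))>0$, there is a first $j\geq0$ with
\[ \nu(B(x,r_{j+1}))\leq16^{s+1}\nu(B(x,r_j)). \]
For $i\leq j$ we have $r_i^{-s}\nu(B(x,r_i))\leq16^{i-j}M_r\nu(x)$. Therefore
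\[ |T_r\nu(x)-T_{r_{j+1}}\nu(x)|\lesssim\sum_{i=1}^{j+1}r_i^{-s}\nu(B(x,r_i))\lesssim M_r\nu(x). \]
Rescale so that $x=0$ and $r_{j+1}=4$. Then $T_{r_{j+1}}\nu(x)=E(0)$, $P\leq M_r\nu(x)$ and $a\lesssim\nu(B_{1/4})$.

Take a Lipschitz function $0\leq\chi\leq1$, equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$. Apply \eqref{split} to $w=\chi e$, where $e$ is a unit vector with $e\cdot E(0)=|E(0)|$. A pair $(x,y)\notin B_1\times B_1$ with $\chi(x)\neq\chi(y)$ has $|x-y|\geq1/2$. So \eqref{osc} and \eqref{hardy} give
\[ |E(0)|\int\chi\,d\nu\lesssim|f|(B_{1/2})+aP+a^2+\int_{B_1}\int_{B_1}\frac{d\nu(x)\,d\nu(y)}{|x-y|^{s-1}}\lesssim aP+|f|(B_2). \]
Since $\int\chi\,d\nu\gtrsim a\geq\nu(B_2)$, we get $|E(0)|\lesssim P+\mathcal M_\nu f(0)$. \qed

\subsection{Suppressed kernels} The idea of suppressing a kernel where the measure is too dense is due to Nazarov, Treil and Volberg \cite{NTV2}. Fix a Lipschitz function $0\leq\omega\leq1$, equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,\infty)$. For a $1$-Lipschitz function $\Phi$ with $\inf\Phi>0$, put
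\[ K_\Phi(x,y)=K(x,y)\,\omega\Big(\frac{|x-y|}{\Phi(x)+\Phi(y)}\Big). \]
This kernel is bounded and antisymmetric, and
\begin{equation}\label{supp}
K_\Phi(x,y)=\begin{cases}K(x,y)&\text{if }|x-y|\geq2\min(\Phi(x),\Phi(y)),\\ 0&\text{if }|x-y|\leq\frac14\max(\Phi(x),\Phi(y)).\end{cases}
\end{equation}

\begin{prop}\label{suppressed}
Let $\nu$ be as in Theorem \ref{HC}. Let $\mathcal G$ be a nonempty set of pairs $(z,\rho)$, with $\rho$ bounded away from $0$, such that $z\in\supp\nu$ and $M_\rho\nu(z)+\mathcal M_\nu f(z)\leq A$. Put
\[ \Phi(x)=\inf_{(z,\rho)\in\mathcal G}(\rho+|x-z|). \]
Then the operator with kernel $K_\Phi$ has norm $\lesssim A$ on $L^2(\nu)$.
\end{prop}

\begin{proof}
Dividing $\nu$ by $A$, we may assume $A=1$. Given $x$ and $r\geq\Phi(x)$, choose $(z,\rho)\in\mathcal G$ with $\rho+|x-z|\leq2r$. Then $\nu(B(x,r))\leq\nu(B(z,3r))\leq3^sr^s$. Using \eqref{size} inside $B(z,4r)$ and \eqref{smooth} outside, we find $|T_r\nu(x)-T_{4r}\nu(z)|\lesssim1$. By \eqref{cotlar} at the point $z$, it follows that $|T_r\nu(x)|\lesssim1$. Taking $r=2\Phi(x)$ and using \eqref{supp}, we obtain
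\[ \Big|\int K_\Phi(x,y)\,d\nu(y)\Big|\lesssim|T_{2\Phi(x)}\nu(x)|+\Phi(x)^{-s}\nu(B(x,2\Phi(x)))\lesssim1. \]

We apply Lemma \ref{T1} with $\lambda(x,r)=3^s\max(r,\Phi(x))^s$, which dominates $\nu(B(x,r))$. The cutoff factor in $K_\Phi$ has gradient $O(1/|x-y|)$ in $x$. So $|K_\Phi(x,y)|\lesssim|x-y|^{-s}$, and $K_\Phi$ satisfies \eqref{smooth} with a larger constant. If $|x-x'|\leq|x-y|/2$ and one of $K_\Phi(x,y)$, $K_\Phi(x',y)$ is nonzero, then $\Phi(x)\leq7|x-y|$ by \eqref{supp}. In that case $\lambda(x,|x-y|)\approx|x-y|^s$. All the hypotheses of the lemma are therefore met.
\end{proof}

\begin{proof}[Proof of part (3) of Theorem \ref{HC}]
A ball of radius $r$ which meets $G_A$ lies in a ball of radius $2r$ centered on $G_A$. This gives the growth. If $G_A\neq\varnothing$, apply Proposition \ref{suppressed} with $\mathcal G=G_A\times\{\varepsilon\}$. Then $\Phi=\varepsilon$ on $G_A$. On $G_A\times G_A$, the kernel $K_\Phi$ differs from that of $T_\varepsilon$ by $O(\varepsilon^{-s}1_{|x-y|\leq\varepsilon})$. By Schur's test, this error has norm $\lesssim A$.
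\end{proof}

\section{The case of codimension at most one}

We prove Theorem \ref{weak}. Here $K$ is the Riesz kernel. Let $\psi$ and $C_1\geq1$ be as in Lemma \ref{repro}, and put
\[ c_0=\frac1{4C_1},\qquad I=\int_{\{|R\nu|>c_0\}}|R\nu|\,d\nu. \]
Splitting $R\nu$ at the level $c_0\leq1/2$ and using \eqref{besi}, we get
\begin{equation}\label{fI}
\nu(\{\mathcal M_\nu f_\nu>1\})\lesssim I.
\end{equation}
By homogeneity, \eqref{cotlar} and \eqref{fI}, the weak type estimate reduces to
\begin{equation}\label{goal}
\nu(\{M\nu>1\})\lesssim I.
\end{equation}
The $L^p$ estimates then follow by integration in $t$, or for $p=\infty$ by taking $t=c^{-1}\|R\nu\|_{L^\infty(\nu)}$.

\subsection{A variational problem} This step follows \cite{ENV}. Let $\upsilon(0)=0$ and $\upsilon'(t)=\min((t-c_0)_+,1)$, and set $V(\xi)=\upsilon(|\xi|)$. The function $V$ is convex and $C^1$, with
\[ V(\xi)\leq|\xi|\,1_{|\xi|>c_0},\qquad|\nabla V|^2\leq2V. \]
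Put $\kappa=\frac12\upsilon(2c_0)>0$, and consider
\[ J(\nu')=\int V(R\nu')\,d\nu'+\kappa\|\nu-\nu'\|,\qquad0\leq\nu'\leq\nu. \]
The densities of these measures form a weak-$*$ compact subset of $L^\infty$, and weak-$*$ convergence implies uniform convergence of $R\nu'$ on $\supp\nu$. So $J$ has a minimizer, which we call $\nu'$. Put $g=\nabla V(R\nu')$. From $J(\nu')\leq J(\nu)\leq I$ we get
\begin{equation}\label{small}
\|\nu-\nu'\|\leq I/\kappa,\qquad\int|g|^2\,d\nu'\leq2I.
\end{equation}

Let $W(y)=\int K(x,y)\cdot g(x)\,d\nu'(x)$. For any Borel set $U$, the derivative of $J(\nu'-t\nu'|_U)$ at $t=0^+$ is nonnegative. This says that
\[ \int_U(V(R\nu')+W)\,d\nu'\leq\kappa\nu'(U). \]
By continuity,
\begin{equation}\label{EL}
V(R\nu')+W\leq\kappa
\end{equation}
on $\supp\nu'$. In fact \eqref{EL} holds on all of $\R^d$. Indeed, $V$ is a supremum of affine functions $e\cdot\xi-\beta$, with $\beta\geq0$ because $V(0)=0$. For each of them, the function
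\[ e\cdot R\nu'(y)+W(y)=\int K(x,y)\cdot(g(x)-e)\,d\nu'(x) \]
is at most $\kappa+\beta$ on $\supp\nu'$, and hence everywhere by Lemma \ref{max}.

\subsection{Balls of high density} Let
\[ H=\{z\in\supp\nu:\ M\nu(z)>1,\ \mathcal M_\nu f_\nu(z)\leq1,\ \mathcal M_\nu(\nu-\nu')(z)\leq1/2\}. \]
By \eqref{besi}, \eqref{fI} and \eqref{small}, it is enough to show that $\nu(H)\lesssim I$. We may assume $H\neq\varnothing$.

For $z\in H$, let $r(z)$ be the largest $r$ with $\nu(B(z,r))=r^s$. These radii are bounded above and away from zero, because $\nu$ is finite and has bounded density. By Vitali's lemma, there are finitely many balls $\Delta_j=B(z_j,r_j)$, with $z_j\in H$ and $r_j=r(z_j)$, such that the $2\Delta_j$ are disjoint and the $10\Delta_j$ cover $H$. Put $H_0=\bigcup_j\Delta_j$. Since $M_{r_j}\nu(z_j)=1$,
\begin{equation}\label{balls}
\nu(H)\leq10^s\nu(H_0),\qquad\nu'(\Delta_j)\geq\tfrac12\nu(\Delta_j)=\tfrac12r_j^s.
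\end{equation}
Define
\[ \psi_j(x)=r_j^{-d}\psi\Big(\frac{x-z_j}{r_j}\Big),\qquad\Psi=\sum_j\nu(\Delta_j)\psi_j. \]
We identify these functions with the corresponding measures.

\begin{lem}\label{RPsi}
We have $\|R\Psi\|_{L^2(\nu)}^2\lesssim\nu(H_0)$.
\end{lem}

\begin{proof}
Apply Proposition \ref{suppressed} with $\mathcal G=\{(z_j,r_j)\}_j$ and $A=2$. As the $2\Delta_j$ are disjoint, $r_j\leq\Phi\leq2r_j$ on $\Delta_j$. By \eqref{supp} and \eqref{tail}, for $y\in\Delta_j$ and $x\in\R^d$,
\[ |R\psi_j(x)-K_\Phi(x,y)|\lesssim\frac{r_j^\gamma}{(r_j+|x-y|)^{s+\gamma}}=:q(x,y). \]
Integrating in $y$ and summing over $j$ gives
\[ |R\Psi(x)|\lesssim\Big|\int_{H_0}K_\Phi(x,y)\,d\nu(y)\Big|+\int_{H_0}q(x,y)\,d\nu(y). \]
The proposition bounds the first term. For the second, note that $\nu(B(y,r))\leq2^sr^s$ when $y\in\Delta_j$ and $r\geq r_j$. Hence
\[ \int q(x,y)|h(x)|\,d\nu(x)\lesssim\mathcal M_\nu(h\nu)(y)\qquad(h\in L^2(\nu)), \]
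and we conclude by duality.
\end{proof}

\subsection{End of the proof} By \eqref{lower}, rescaled, and \eqref{balls},
\[ \int|R\nu'|\,\psi_j\,dx\geq\frac1{2C_1}=2c_0. \]
Jensen's inequality gives $\int V(R\nu')\,\psi_j\,dx\geq2\kappa$. We now integrate \eqref{EL} against $\Psi$, which has mass $\nu(H_0)$:
\[ 2\kappa\nu(H_0)\leq\int V(R\nu')\,\Psi\,dx\leq\kappa\nu(H_0)-\int g\cdot R\Psi\,d\nu'. \]
By \eqref{small} and Lemma \ref{RPsi}, the last integral is $O((I\,\nu(H_0))^{1/2})$. Thus $\nu(H_0)\lesssim I$, and \eqref{goal} follows from \eqref{balls}. \qed

\section{Hardy type inequalities for positive measures}

It remains to prove Lemma \ref{force} and \eqref{hardy}. From Sections 4 to 6 we borrow only the elementary formulas \eqref{osc} and \eqref{split}.

Let $\mathcal D_\eta$ be the family of half-open dyadic cubes of side $\eta\in2^{\mathbb Z}$. We measure the concentration of a finite measure $\sigma$ by
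\[ N(\sigma)=\sup_{\eta}\ \eta^{-D}\sum_{Q\in\mathcal D_\eta}\sigma(Q)^2. \]
Two points at distance at most $\eta$ lie in equal or adjacent cubes of $\mathcal D_\eta$. Hence $(\sigma\times\sigma)(\{|x-y|\leq h\})\lesssim N(\sigma)h^D$ for all $h>0$. Since $D>s-1$, summing over dyadic scales gives
\begin{equation}\label{energy}
\iint_{|x-y|\leq h}\frac{d\sigma(x)\,d\sigma(y)}{|x-y|^{s-1}}\lesssim N(\sigma)\,h^{D+1-s}.
\end{equation}

\subsection{Monotone vector fields} A field $v$ is \emph{monotone} if $(v(x)-v(y))\cdot(x-y)\geq0$ for all $x,y$. For such a field the integrand in \eqref{fdef} is nonnegative. We look for a bounded monotone field which stretches many clusters of $\sigma$ at the same time.

\begin{lem}\label{convex}
Let $p_i$ be finitely many points of $\R^m$, not necessarily distinct, and let $a_i>0$ with $\sum_i a_i=1$. There is a convex function $u\in C^2(\R^m)$ with bounded Hessian such that $|\nabla u|\leq1$,
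\[ \tr\nabla^2u(p_i)\gtrsim a_i^{1/m},\qquad\text{and}\qquad \nabla^2u(x)\geq e^{-|x-x'|}\,\nabla^2u(x')\quad\text{for all }x,x'. \]
\end{lem}

\begin{proof}
Let $\mathbb B$ be the open unit ball of $\R^m$. By Brenier's theorem \cite{Br}, there is a convex function $\zeta$ on $\mathbb B$ whose gradient pushes the normalized Lebesgue measure forward to $\sum_i a_i\delta_{p_i}$. Put
\[ \phi(x)=\sup_{\xi\in\mathbb B}(x\cdot\xi-\zeta(\xi)). \]
This function is convex and $1$-Lipschitz. If $\nabla\zeta(\xi)=p_i$, then $\xi$ is a subgradient of $\phi$ at $p_i$. These $\xi$ fill a set of measure at least $a_i|\mathbb B|$. So $\phi$ has two subgradients $\xi_i,\xi_i'$ at $p_i$ with $|\xi_i-\xi_i'|\gtrsim a_i^{1/m}$.

Let $\varrho(z)=ce^{-|z|}$ have integral $1$, and put $u=\phi*\varrho$. Then $u$ is convex, $|\nabla u|\leq1$, and $\partial_j\partial_lu=\partial_j\phi*\partial_l\varrho$ is bounded and continuous. The function
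\[ z\mapsto u(x+z)-e^{-|x-x'|}u(x'+z)=\int\phi(z+y)\big(\varrho(y-x)-e^{-|x-x'|}\varrho(y-x')\big)\,dy \]
is convex, because the weight is nonnegative. This gives the inequality between Hessians.

Finally, write $\hat z=z/|z|$. Monotonicity of the subdifferential gives $\nabla\phi(p_i+z)\cdot\hat z\geq\max(\xi_i\cdot\hat z,\xi_i'\cdot\hat z)$ for almost every $z$. Linear functions of $\hat z$ have zero integral against $\varrho$, so
\[ \tr\nabla^2u(p_i)=\int\nabla\phi(p_i+z)\cdot\hat z\,\varrho(z)\,dz\geq\frac12\int|(\xi_i-\xi_i')\cdot\hat z|\,\varrho(z)\,dz\gtrsim a_i^{1/m}.\qedhere \]
\end{proof}

We have no control on the direction in which $\nabla u$ stretches. The clusters must therefore be thick in $m$ directions. Choosing the scale of greatest concentration takes care of this.

\begin{lem}\label{transport}
Let $\sigma\neq0$ be compactly supported with $N(\sigma)<\infty$. There is a monotone Lipschitz field $v$ on $\R^d$ with $|v|\leq1$ and
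\[ \iint\frac{(v(x)-v(y))\cdot(x-y)}{|x-y|^{s+1}}\,d\sigma(x)\,d\sigma(y)\gtrsim N(\sigma)^{1+1/m}\|\sigma\|^{-2/m}. \]
\end{lem}

\begin{proof}
Both sides are quadratic in $\sigma$, and they behave in the same way under dyadic dilations because $D(1+1/m)=s$. Writing $N=N(\sigma)$, we may thus assume
\[ \|\sigma\|=1,\qquad\sum_{Q\in\mathcal D_1}\sigma(Q)^2\geq N/2. \]
For a unit cube $Q$ with $\sigma(Q)>0$, let $\Gamma_Q$ be the covariance matrix of the probability measure $\sigma|_Q/\sigma(Q)$. Given a dyadic $\tau<1$, call $Q$ \emph{thin} if the $m$-th largest eigenvalue of $\Gamma_Q$ is at most $\tau^2$.

In a thin cube, the mean square distance to some affine $(m-1)$-plane is at most $d\tau^2$. So half of the mass of $Q$ lies within $\sqrt{2d}\,\tau$ of that plane, hence in $O(\tau^{1-m})$ cubes of $\mathcal D_\tau$. By the Cauchy--Schwarz inequality,
\[ \sum_{Q\text{ thin}}\sigma(Q)^2\lesssim\tau^{1-m}\sum_{Q'\in\mathcal D_\tau}\sigma(Q')^2\leq\tau^{D-m+1}N. \]
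By \eqref{D}, we can fix $\tau$, depending only on $d$ and $s$, so that the left side is at most $N/4$.

If $Q$ is not thin, the principal $m\times m$ minors of $\Gamma_Q$ add up to at least $\tau^{2m}$. The eigenvalues of $\Gamma_Q$ are at most $d$. Hence $\pi\Gamma_Q\pi^*\geq c\,\mathrm{Id}$ for some coordinate projection $\pi:\R^d\to\R^m$, with $c=c(d,s)>0$. There are only $\binom dm$ such projections. So for one of them, the family $\mathcal Q$ of cubes with this property satisfies
\[ \sum_{Q\in\mathcal Q}\sigma(Q)^2\gtrsim N. \]

Let $p_Q$ be the image under $\pi$ of the center of $Q$. Apply Lemma \ref{convex} to all the points $p_Q$, with weights $\sigma(Q)$, and put $v=\nabla(u\circ\pi)$. This field is monotone, Lipschitz and bounded by $1$. For $x,y\in Q$,
\[ (v(x)-v(y))\cdot(x-y)\geq e^{-\sqrt d}\,\nabla^2u(p_Q)\,\pi(x-y)\cdot\pi(x-y). \]
If $Q\in\mathcal Q$, the integral of the right side over $Q\times Q$ equals
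\[ 2e^{-\sqrt d}\sigma(Q)^2\tr\big(\nabla^2u(p_Q)\,\pi\Gamma_Q\pi^*\big)\gtrsim\sigma(Q)^{2+1/m}. \]
We have $|x-y|\leq\sqrt d$ on $Q\times Q$, and all other pairs make a nonnegative contribution. The double integral in the statement is therefore at least a constant times
\[ \sum_{Q\in\mathcal Q}\sigma(Q)^{2+1/m}\geq\Big(\sum_{Q\in\mathcal Q}\sigma(Q)^2\Big)^{1+1/m}\gtrsim N^{1+1/m}. \]
Here we used H\"older's inequality and $\sum_Q\sigma(Q)\leq1$.
\end{proof}

\subsection{A global inequality} The following estimate is of Michael--Simon type, with the force in the role of the mean curvature.

\begin{prop}\label{MS}
If $K$ is repulsive and $\nu$ is diffuse, then
\[ N(\nu)^{1+1/m}\lesssim\|\nu\|^{2/m}F(\nu). \]
\end{prop}

\begin{proof}
By antisymmetry, every bounded Borel field $w$ satisfies
\begin{equation}\label{anti}
\int w\cdot T_\varepsilon\nu\,d\nu=\frac12\iint_{|x-y|>\varepsilon}(w(x)-w(y))\cdot K(x,y)\,d\nu(x)\,d\nu(y).
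\end{equation}
Let $\nu_j\uparrow\nu$ be as in the definition of diffuseness, so that $N(\nu_j)<\infty$. Take for $w$ the field given by Lemma \ref{transport} for $\nu_j$. The integrand on the right is then nonnegative, and replacing $\nu$ by $\nu_j$ there can only decrease the integral. Letting $\varepsilon\to0$ and using \eqref{size}, we get $N(\nu_j)^{1+1/m}\lesssim\|\nu\|^{2/m}F(\nu)$. Finally, $N(\nu_j)\uparrow N(\nu)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{force}]
Proposition \ref{MS} gives $N(\nu)<\infty$. By \eqref{energy}, the double integral in \eqref{fdef} converges absolutely. By \eqref{anti}, the right side of \eqref{fdef} is at most $F(\nu)\sup|w|$ in modulus. The Riesz representation theorem provides $f_\nu$.
\end{proof}

\subsection{Localization} We now prove \eqref{hardy}. We may assume $B=B_1$ and $\nu(B_1)>0$. We use the notation $\nu_0$, $a$, $P$, $E$ of Section 5.1, and put
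\[ X=aP+|f_\nu|(B_2),\qquad N_\rho=N(\nu|_{B_\rho}). \]
Note that $a^2\lesssim X$ and $N_\rho\leq N(\nu)<\infty$. By \eqref{energy}, it suffices to show that $N_1\lesssim X$.

Let $1\leq\rho<\rho+2h\leq2$. Choose $0\leq\chi\leq1$ with Lipschitz constant $1/h$, equal to $1$ on $B_\rho$ and supported in $B_{\rho+h}$. Take the field given by Lemma \ref{transport} for $\nu|_{B_\rho}$ and subtract its mean with respect to $\chi\nu$. The resulting field $v$ has the same increments, $|v|\leq2$, and $\int\chi v\,d\nu=0$.

We apply \eqref{split} to $w=\chi v$. The left side is $O(X)$. The term $\int w\cdot E\,d\nu$ is also $O(X)$, by \eqref{osc} and because $w$ has mean zero. In the double integral, write
\[ w(x)-w(y)=\frac{\chi(x)+\chi(y)}2\,(v(x)-v(y))+\frac{v(x)+v(y)}2\,(\chi(x)-\chi(y)). \]
The first term makes a nonnegative contribution for every pair $(x,y)$. Keeping only the pairs in $B_\rho\times B_\rho$, we see that its total is $\gtrsim N_\rho^{1+1/m}a^{-2/m}$.

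For the second term, the pairs with $|x-y|>h$ contribute $O(h^{-s}a^2)$. If $|x-y|\leq h$ and $\chi(x)\neq\chi(y)$, then both points lie in $B_{\rho+2h}$. By \eqref{energy}, these pairs contribute $O(h^{D-s}N_{\rho+2h})$. Since $h\leq1$ and $a^2\lesssim X$, we arrive at
\[ N_\rho^{1+1/m}\lesssim h^{-s}X^{1/m}(X+N_{\rho+2h}). \]
In terms of $Y(\rho)=1+N_\rho/X$ and $\vartheta=m/(m+1)<1$, this gives
\[ Y(\rho)\leq\big(Ch^{-s}\,Y(\rho+2h)\big)^{\vartheta}. \]
We iterate with $\rho_j=2-2^{-j}$ and $h_j=2^{-j-2}$. For every $l\geq1$,
\[ \log Y(1)\leq\sum_{j=0}^{l-1}\vartheta^{j+1}\log\big(C2^{(j+2)s}\big)+\vartheta^l\log Y(2). \]
The series converges and $Y(2)$ is finite. Letting $l\to\infty$ gives $Y(1)\lesssim1$, that is, $N_1\lesssim X$. This proves \eqref{hardy} and completes the proof of Theorem \ref{HC}. \qed

\appendix

\section{Two facts on Riesz potentials}

Here $d\geq2$, $d-1\leq s<d$, and $K(x,y)=K(x-y)$ is the Riesz kernel. Both facts are standard and are used in \cite{ENV,JNRT}. We include the short proofs.

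\begin{lem}\label{max}
Let $h$ be a bounded measurable vector field which vanishes outside a compact set $S$, and let $u(y)=\int K(x-y)\cdot h(x)\,dx$. If $t>0$ and $u\leq t$ on $S$, then $u\leq t$ on $\R^d$.
\end{lem}

\begin{proof}
The function $u$ is continuous, smooth outside $S$, and tends to $0$ at infinity. Put $\beta=(d+1-s)/2\in(1/2,1]$. The kernel $K$ is a multiple of the gradient of the fundamental solution of $(-\Delta)^\beta$, so $(-\Delta)^\beta u=0$ outside $S$. If $\beta=1$, the classical maximum principle applies. If $\beta<1$ and $\sup u>t$, the supremum is attained at a point $y\notin S$. Then
\[ (-\Delta)^\beta u(y)=c\int\frac{u(y)-u(z)}{|y-z|^{d+2\beta}}\,dz>0, \]
which is a contradiction.
\end{proof}

\begin{lem}\label{repro}
Let $\psi(x)=c(1+|x|)^{s-2d}$, with $c$ chosen so that $\int\psi=1$, and let $\gamma=(d-s)/2$. There is $C_1\geq1$ such that every compactly supported measure $\sigma$ with bounded Lebesgue density satisfies
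\begin{equation}\label{lower}
\sigma(B_1)\leq C_1\int|R\sigma|\,\psi\,dx.
\end{equation}
Moreover,
\begin{equation}\label{tail}
|R\psi|\lesssim1\ \text{ on }\R^d,\qquad|R\psi(z)-K(z)|\lesssim|z|^{-s-\gamma}\ \text{ for }|z|\geq1.
\end{equation}
\end{lem}

\begin{proof}
Take $\varphi\in C_c^\infty$ with $\varphi\geq1_{B_1}$. Let $\xi=c'\nabla\varphi$ if $s=d-1$, and $\xi=c'\nabla\varphi*|\cdot|^{s+1-2d}$ otherwise. In both cases $|\xi|\lesssim\psi$. The Fourier transforms of $K$ and $\xi$ are multiples of $\zeta|\zeta|^{s-d-1}$ and $\zeta|\zeta|^{d-1-s}\hat\varphi(\zeta)$. So, for the right $c'$,
\[ \int K(x-y)\cdot\xi(x)\,dx=\varphi(y). \]
Integrating against $\sigma$ gives \eqref{lower}.

The bound $|R\psi|\lesssim1$ holds because $s<d$. For $|z|\geq1$, write
\[ R\psi(z)-K(z)=\int(K(z-y)-K(z))\,\psi(y)\,dy. \]
The region $|y|>|z|/2$ contributes $O(|z|^{-d})$. The rest contributes at most a constant times
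\[ |z|^{-s-1}\int_{|y|\leq|z|}|y|\,\psi(y)\,dy\lesssim|z|^{-d}\log(2|z|). \]
This proves \eqref{tail}.
\end{proof}

\end{document}
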